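# Schreier's problem for real analytic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable set of real analytic diffeomorphisms of $\mathbb R^n$, $n\geq 2$, lies in a finitely generated group of real analytic diffeomorphisms. More precisely, for any sequence $f_k$ of orientation-preserving analytic diffeomorphisms there are 21 analytic diffeomorphisms in which $f_k$ is a word of length at most $54k+30$. This solves the real analytic version of Schreier's problem from the Scottish Book in these dimensions; the smooth version is due to Le Roux and Mann. It follows that every element of the group is distorted, and that all isometric actions of the group have bounded orbits. The proof rests on a stability theorem for analytic Schottky groups of infinite rank. The same theorem shows that the group of analytic diffeomorphisms of a cylinder $N\times\mathbb R$ of finite type which are isotopic to the identity is uniformly simple.

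**Contents**

1. Introduction
2. Analytic approximation of words
3. Schottky systems
4. Stability of Schottky systems
5. Countable groups of analytic diffeomorphisms
6. Normal subgroups

## 1. Introduction

### 1.1 Countable subgroups of transformation groups

In 1949, G. Higman, B. H. Neumann and H. Neumann embedded an arbitrary countable group in a group with two generators ([HNN]). It is harder to find such an embedding inside a prescribed group. In Problem 111 of the Scottish Book ([Mau], 1935), J. Schreier asked whether this is possible in the group of permutations of an infinite set, and in the group of homeomorphisms of an interval.

A group $G$ has **the Schreier property** if each countable subset of $G$ is contained in a finitely generated subgroup. It is **strongly distorted** if there are numbers $m,\ell_1,\ell_2,\dots$ such that, for each sequence $f_k\in G$, one can find $m$ elements of $G$ in which every $f_k$ is a word of length at most $\ell_k$.

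F. Galvin solved Schreier's problem for permutations ([Ga]). Strong distortion for homeomorphisms of spheres is due to D. Calegari, M. Freedman and Y. de Cornulier ([CF]). F. Le Roux and K. Mann ([LM]) solved the problem for the interval. They also proved that the group of $C^r$-diffeomorphisms of $\mathbb R^n$ is strongly distorted for $0\leq r\leq\infty$, $r\neq n+1$.

In these proofs, the given transformations are cut into pieces with controlled supports. Infinitely many pieces are stored in a single transformation, on disjoint sets, and recovered by taking commutators. None of these operations is available for analytic maps, because an analytic diffeomorphism of a connected manifold is determined by any of its germs. The aim of this paper is to show that the conclusion holds nevertheless, in dimension at least 2.

### 1.2 Normal subgroups

Compactly supported smooth isotopies of a connected manifold generate a simple group, by the work of D. Epstein, M. Herman, J. Mather and W. Thurston (see [Ba]). If the manifold is open and the supports are arbitrary, simplicity is lost: for instance, the compactly supported elements form a proper normal subgroup. The normal subgroups in this situation were studied by W. Ling, D. McDuff ([McD]) and P. Schweitzer ([Sch]).

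In the analytic category, Herman proved simplicity of the identity component for tori ([He1]). T. Tsuboi proved perfectness for closed manifolds with suitable circle actions ([Ts]). Herman also considered the group of analytic diffeomorphisms of $\mathbb R^n$ ([He2]), and we claim no priority for the bare simplicity statement in that case. We treat all cylinders $N\times\mathbb R$ of finite type, with no assumption on the symmetries of $N$, and obtain a uniform bound.

### 1.3 Schottky groups in place of disjoint supports

Suppose that a system of equations $w_k(g_1,\dots,g_m)=f_k$ with analytic right-hand sides has a smooth solution. Replacing the $g_i$ by analytic approximations, we solve the system up to analytic errors $e_k$. For infinitely many equations the errors cannot all be kept small. However, each $e_k$ can be made small outside a compact set depending on $k$.

To absorb the errors, we use a free group with generators $b_1,b_2,\dots$ acting properly on the plane, with $b_k$ pairing two distant half-planes. We show that the maps $e_kb_k$ again generate a proper action, smoothly conjugate to the first one. The two quotients are diffeomorphic analytic manifolds, hence analytically diffeomorphic. This gives a single analytic map $h$ such that $e_k=hb_kh^{-1}b_k^{-1}$ for all $k$.

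Two classical ideas enter here. Recording a sequence of elements by one conjugation between free groups of infinite rank is the device of [HNN]. Passing to the quotient to obtain an analytic conjugacy is familiar from the Abel equation (see [BL]) and from the theory of proper actions ([Il], [Ku]). Our contribution is the stability statement, Theorem 4.2, which allows one to carry out the first construction inside the group of analytic diffeomorphisms.

### 1.4 Main results

Throughout the paper, "analytic" means real analytic and "smooth" means $C^\infty$. We denote by $G^\infty(M)$ the group of smooth diffeomorphisms of $M$ which are smoothly isotopic to the identity, and by $G^\omega(M)$ the subgroup of its analytic elements. Thus $G^\omega(\mathbb R^n)$ is the group of all orientation-preserving analytic diffeomorphisms of $\mathbb R^n$.

A manifold is **of finite type** if it is diffeomorphic to the interior of a compact manifold with boundary. The boundary may be empty, and the manifold may be a point.

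**Theorem 1.1:** Let $n\geq 2$, and let $f_1,f_2,\dots\in G^\omega(\mathbb R^n)$. Then there are 21 elements of $G^\omega(\mathbb R^n)$ in which each $f_k$ is a word of length at most $54k+30$.

**Proof:** Theorem 5.5 (i). ∎

**Corollary 1.2:** Let $n\geq 2$. Every action of $G^\omega(\mathbb R^n)$ by isometries on a metric space has bounded orbits. The group is not the union of a strictly increasing sequence of subgroups. Each of its elements of infinite order is distorted, at any prescribed rate, in a finitely generated subgroup.

**Proof:** Corollary 5.6. ∎

The Schreier property holds for a larger class of manifolds.

**Theorem 1.3:** Let $N$ be a connected analytic manifold of finite type. Then $G^\omega(N\times\mathbb R^2)$ has the Schreier property.

**Proof:** Theorem 5.5 (ii). ∎

For the normal subgroups, one factor $\mathbb R$ is enough.

**Theorem 1.4:** Let $N$ be a connected analytic manifold of finite type, and $M=N\times\mathbb R$. Then there is a number $C$, depending only on $M$, with the following property. For any $f\neq\mathrm{Id}$ in $G^\omega(M)$, every element of $G^\omega(M)$ is a product of at most $C$ conjugates of $f^{\pm1}$. In particular, $G^\omega(M)$ is simple.

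**Proof:** Theorem 6.6. ∎

We do not settle the Schreier property for the analytic diffeomorphisms of the line. Our method does not apply there, since no non-abelian free group acts properly on $\mathbb R$.

## 2. Analytic approximation of words

In this section we estimate the errors which appear when the letters of a word are replaced by analytic approximations. All manifolds are Hausdorff and second countable.

### 2.1 Slow isotopies

**Definition 2.1:** **An isotopy** of $M$ is a smooth family of diffeomorphisms $e_s$, $s\in[0,1]$, with $e_0=\mathrm{Id}$. Its **endpoint** is $e_1$, and its **velocity** is the vector field $X_s=(\partial_se_s)\circ e_s^{-1}$.

Let $M$ carry a complete Riemannian metric. The isotopy is **slow on** $A\subset M$ if $|X_s|\leq1$ on $A$ for all $s$. It is **slow** if this holds for $A=M$, and **slow at infinity** if this holds on the complement of a compact set.

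**Remark 2.2:** A slow isotopy moves each point by a distance at most 1. By completeness, any smooth time-dependent vector field of norm at most 1 is the velocity of an isotopy.

We use the approximation theorem of H. Whitney, C. Morrey and H. Grauert.

**Theorem 2.3:** Let $X,Y$ be analytic manifolds. Then analytic maps are dense in $C^\infty(X,Y)$ with respect to the strong (Whitney) topology.

**Proof:** [Gr]; see also [Hi, Chapter 2, §5]. ∎

**Lemma 2.4:** Let $g:X\to Y$ be a smooth diffeomorphism of analytic manifolds. Fix a complete metric on $Y$ and a continuous function $\varepsilon:Y\to(0,1]$. Then there is an isotopy $\psi_s$ of $Y$ such that $\psi_1\circ g$ is analytic, the velocity of $\psi_s$ has norm at most $\varepsilon$, and $\|D(\psi_s^{\pm1})\|\leq2$.

**Proof:** For a vector field $\xi$ on $Y$, put $\psi_s(y)=\exp_y(s\xi(y))$. Consider the fields satisfying $|\xi|+|\nabla\xi|<\eta$, where $\eta$ is a positive continuous function. This set is preserved by multiplication by $s\in[0,1]$.

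Diffeomorphisms form an open set in the strong $C^1$-topology ([Hi, Chapter 2, §1]). Therefore, for $\eta$ small enough, all the $\psi_s$ are diffeomorphisms with the required bounds on derivatives. The bound on the velocity holds as soon as $\eta(y)$ is at most the minimum of $\varepsilon$ on the closed unit ball around $y$.

Every smooth map sufficiently close to the identity in the strong topology is equal to $\psi_1$ for such a field $\xi$. Apply this to $g'g^{-1}$, where $g'$ is an analytic approximation of $g$. ∎

### 2.2 Sequences of words

**A word with analytic coefficients** is an element $w$ of the free product of $G^\omega(M)$ and a free group on $m$ letters. For $g=(g_1,\dots,g_m)\in G^\infty(M)^m$, its value is denoted by $w(g)$.

**Proposition 2.5:** Let $M$ be an analytic manifold with a complete metric, $g\in G^\infty(M)^m$, and $w_1,w_2,\dots$ words with analytic coefficients. Then there exists $g'\in G^\omega(M)^m$ such that
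$$w_k(g')=e_k\,w_k(g),$$
where each $e_k$ is the endpoint of an isotopy which is slow at infinity. For $k=1$, the isotopy can be taken slow everywhere.

**Proof. Step 1:** Let $\varepsilon\leq1$ be a positive continuous function, to be chosen in Step 3. Let $\psi_{i,s}$ be the isotopies which Lemma 2.4 associates with $g_i$ and $\varepsilon$. Put $g_s=(\psi_{i,s}g_i)_i$, and let $g'$ be the value of this family at $s=1$.

For a word $w$, the isotopy $E_s=w(g_s)w(g)^{-1}$ can be written as
$$E_s=\theta_{1,s}\cdots\theta_{\ell,s},\qquad \theta_{j,s}=c_j\,\psi_{i(j),s}^{\pm1}\,c_j^{-1},$$
where the diffeomorphisms $c_j$ depend only on $w$ and $g$. If $Y_{j,s}$ denotes the velocity of $\theta_{j,s}$, then the velocity of $E_s$ is
$$\sum_{j=1}^{\ell}(\theta_{1,s}\cdots\theta_{j-1,s})_*Y_{j,s}.\tag{2.1}$$

**Step 2:** Choose a locally finite cover of $M$ by compact sets $A_\nu$. The maps $\psi_{i,s}^{\pm1}$ move points by at most 1 and have derivatives bounded by 2, whatever $\varepsilon$ is. The velocity of $\psi_{i,s}^{-1}$ at $y$ has norm at most $2\varepsilon(\psi_{i,s}y)$. Consequently, the norm of (2.1) on $A_\nu$ is at most
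$$\lambda_\nu\max_{A'_\nu}\varepsilon,$$
where the constant $\lambda_\nu$ and the compact set $A'_\nu$ do not depend on $\varepsilon$.

Here $A'_\nu$ is obtained from $A_\nu$ by a fixed finite sequence of operations: applying some $c_j^{\pm1}$, taking the closed 1-neighbourhood, and taking unions. Since the metric is complete, these operations preserve compactness of sets and local finiteness of families. Hence there is a positive continuous function $\varepsilon_w$ such that $\lambda_\nu\varepsilon_w\leq1$ on $A'_\nu$ for all $\nu$.

**Step 3:** Using an exhaustion of $M$, choose $\varepsilon$ such that $\varepsilon\leq\varepsilon_{w_1}$ everywhere and, for each $k$, $\varepsilon\leq\varepsilon_{w_k}$ outside a compact set $K_k$. For the word $w_k$, only finitely many of the sets $A'_\nu$ meet $K_k$. The corresponding isotopy $E_s$ is therefore slow on all but finitely many $A_\nu$. For $k=1$ it is slow on all of them. ∎

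## 3. Schottky systems

We recall the classical construction of Schottky groups, in the form needed for diffeomorphisms. In this section, $M$ is connected.

### 3.1 Fundamental domains

**Definition 3.1:** **A Schottky system** on $M$ is a finite or countable family of diffeomorphisms $b_k$, together with closed subsets $D_k^-,D_k^+\subset M$, called **the half-spaces**, such that:

* the half-spaces are non-empty smooth submanifolds with boundary, of full dimension, which are pairwise disjoint and form a locally finite family;
* $b_k(M\setminus\operatorname{int}D_k^-)=D_k^+$ for all $k$.

The boundaries $W_k^\pm=\partial D_k^\pm$ are called **the walls**. Put $P=M\setminus\bigcup\operatorname{int}D_k^\pm$, and let $F$ be the free group on the symbols $b_k$, acting on $M$. The sets $\gamma P$, $\gamma\in F$, are called **the tiles**. The system is **complete** if the tiles cover $M$.

Note that $b_k(W_k^-)=W_k^+$ and $b_k^{-1}(M\setminus\operatorname{int}D_k^+)=D_k^-$.

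**Lemma 3.2:** Let $(b_k,D_k^\pm)$ be a complete Schottky system.

**(i)** The action of $F$ is free and proper.

**(ii)** Let $(b'_k,D_k^\pm)$ be another complete system with the same half-spaces, such that $b'_k=b_k$ on a neighbourhood $O_k$ of $W_k^-$ for each $k$. Then there is a unique diffeomorphism $h$ which is the identity on $P$ and satisfies $hb_kh^{-1}=b'_k$ for all $k$. If the $b'_k$ depend smoothly on a parameter, with the $O_k$ fixed, then so does $h$.

**Proof. Step 1:** Let $\gamma$ be a reduced word whose leftmost letter is $b_k^{\pm1}$. By induction on the length, $\gamma P\subset D_k^\pm$, and $\gamma P\subset\operatorname{int}D_k^\pm$ if the length is at least 2. Hence the only other tiles which meet $P$ are the $b_k^{\pm1}P$, and they meet it along the walls $W_k^\pm$.

The half-spaces are disjoint and locally finite. Therefore, a point of $W_k^\pm$ has a neighbourhood which is contained in $P\cup b_k^{\pm1}P$ and meets no other tile. Any other point of $P$ has a neighbourhood in $P$ which meets no other tile.

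By completeness, each point of $M$ has a neighbourhood meeting at most two tiles. For two such neighbourhoods $U,V$, there are at most four $\gamma\in F$ with $\gamma U\cap V\neq\emptyset$. The action is therefore proper. It is free because $F$ is torsion-free.

**Step 2:** For $\gamma\in F$, denote by $\gamma'$ the same word in the $b'_k$. We are forced to put $h(\gamma x)=\gamma'x$ for $x\in P$. This is well defined by Step 1, because $b_k=b'_k$ on $W_k^-$. Exchanging the two systems, we obtain the inverse map.

The maps $b'_kb_k^{-1}$ and $(b'_k)^{-1}b_k$ are equal to the identity near $W_k^+$ and $W_k^-$, respectively. Hence $h=\mathrm{Id}$ in a neighbourhood of $P$, and $h=\gamma'\gamma^{-1}$ in a neighbourhood of $\gamma P$. This formula shows that $h$ is a diffeomorphism, depending smoothly on the parameter. ∎

### 3.2 Analytic conjugacy

The following statement is well known (compare [Il], [Ku]). We include the proof to keep track of the isotopy class.

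**Proposition 3.3:** Suppose that two free proper actions of a discrete group on $M$ by analytic diffeomorphisms are conjugate by $h\in G^\infty(M)$. Then they are conjugate by an element of $G^\omega(M)$.

**Proof:** The quotients $X,Y$ are analytic manifolds, and $h$ induces a smooth diffeomorphism $\bar h:X\to Y$. By Lemma 2.4, there is an isotopy $\psi_s$ of $Y$ such that $\psi_1\bar h$ is analytic. Lift it to an isotopy $\tilde\psi_s$ of $M$. By uniqueness of lifts, $\tilde\psi_s$ commutes with the second action. Then $\tilde\psi_1h$ is analytic, isotopic to the identity, and conjugates the two actions. ∎

## 4. Stability of Schottky systems

A perturbation of a complete system need not be complete. We control completeness by a function which decreases as a point is moved back towards $P$.

### 4.1 Height functions

**Definition 4.1:** Consider a Schottky system on a connected complete Riemannian manifold $M$. A 1-Lipschitz function $\rho:M\to[0,\infty)$ is called **a height function** for this system if the following two conditions hold.

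**(H1)** Any two distinct half-spaces are at distance at least 10.

**(H2)** If $z$ is at distance at most 2 from a half-space different from $D_k^\mp$, then $\rho(b_k^{\pm1}z)\geq\rho(z)+3$.

We denote by $r_k$ the infimum of $\rho$ on $D_k^-\cup D_k^+$.

A height function for a system is also a height function for each of its subsystems. In the next theorem, nothing is assumed about the $k$-th isotopy on the set $\{\rho<r_k-5\}$.

**Theorem 4.2:** Let $(b_k,D_k^\pm)$ be a Schottky system with a height function $\rho$. Then it is complete.

Moreover, for each $k$ let $e_k$ be the endpoint of an isotopy $e_{k,s}$ which is slow on $\{\rho\geq r_k-5\}$. Then there exists $h\in G^\infty(M)$ such that
$$e_kb_k=hb_kh^{-1}\quad\text{for all }k.$$
If $M$, the $b_k$ and the $e_k$ are analytic, then $h$ can be chosen in $G^\omega(M)$.

**Proof. Step 1:** If a trajectory $s\mapsto e_{k,s}(x)$ meets the set $\{\rho\geq r_k-3\}$, then its length is at most 1. Indeed, $\rho$ is 1-Lipschitz and the speed is at most 1 on $\{\rho\geq r_k-5\}$. In time at most 1, forwards or backwards, such a trajectory cannot leave $\{\rho\geq r_k-4\}$.

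**Step 2:** We construct half-spaces for the maps $e_{k,s}b_k$. Let $X_{k,s}$ be the velocity of $e_{k,s}$. Choose smooth functions $\chi_k:M\to[0,1]$, equal to 1 on the 2-neighbourhood of $W_k^+$ and supported in its 3-neighbourhood.

By (H1), the supports of the $\chi_k$ are at distance at least 4 from one another. On the support of $\chi_k$ we have $\rho\geq r_k-3$. Hence $\sum_k\chi_kX_{k,s}$ is the velocity of a slow isotopy $\varphi_s$.

The map $\varphi_s$ is the identity on the 1-neighbourhood of each $D_k^-$. By Step 1, it coincides with $e_{k,s}$ on the open 1-neighbourhood of $W_k^+$. The isotopy $\varphi_s^{-1}e_{k,s}$ is stationary near $W_k^+$, so it preserves $D_k^+$. Thus
$$e_{k,s}(D_k^+)=\varphi_s(D_k^+),\qquad D_k^-=\varphi_s(D_k^-).$$
It follows that the maps $e_{k,s}b_k$ form a Schottky system with half-spaces $\varphi_s(D_k^\pm)$.

**Step 3:** We prove that this system is complete. Fix $s$, and write $P'=\varphi_s(P)$. We claim that any $x\notin P'$ is taken by one of the maps $(e_{k,s}b_k)^{\pm1}$ to a point $y$ such that
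$$y\in P'\quad\text{or}\quad\rho(y)\leq\rho(x)-1.\tag{4.1}$$

Suppose first that $x\in\operatorname{int}D_k^-$. Put $z=b_kx$ and $y=e_{k,s}z$, so that $y\notin\varphi_s(D_k^+)$. If $\rho(y)\leq r_k-1$, then (4.1) holds, because $\rho(x)\geq r_k$. Otherwise $\operatorname{dist}(y,z)\leq1$, by Step 1. If, in addition, $y\notin P'$, then $y\in\varphi_s(D)$ for a half-space $D\neq D_k^+$. Since $\varphi_s$ is slow, $\operatorname{dist}(z,D)\leq2$. Now (H2) gives
$$\rho(x)=\rho(b_k^{-1}z)\geq\rho(z)+3\geq\rho(y)+2.$$

Suppose next that $x\in\operatorname{int}\varphi_s(D_k^+)$. Then $x=e_{k,s}z$ with $z\in\operatorname{int}D_k^+$, and $\operatorname{dist}(x,z)\leq1$ by Step 1. Put $y=b_k^{-1}z$, so that $y\notin D_k^-$. If $y\notin P'$, then $y$ is at distance at most 1 from a half-space different from $D_k^-$. By (H2),
$$\rho(x)\geq\rho(z)-1=\rho(b_ky)-1\geq\rho(y)+2.$$

This proves (4.1). Since $\rho\geq0$, every orbit meets $P'$, and the system is complete. For $s=0$ we obtain the completeness of the original system.

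**Step 4:** The maps $\varphi_s^{-1}e_{k,s}b_k\varphi_s$ form a complete system with the half-spaces $D_k^\pm$. The $k$-th of them coincides with $b_k$ on the set
$$\{x\mid\operatorname{dist}(x,W_k^-)<1,\ \operatorname{dist}(b_kx,W_k^+)<1\},$$
which is a neighbourhood of $W_k^-$ independent of $s$. Lemma 3.2 (ii) gives a smooth family $h_s$, with $h_0=\mathrm{Id}$, such that
$$h_sb_kh_s^{-1}=\varphi_s^{-1}e_{k,s}b_k\varphi_s.$$
Take $h=\varphi_1h_1\in G^\infty(M)$. In the analytic case, apply Lemma 3.2 (i) and Proposition 3.3. ∎

### 4.2 Two examples

**Example 4.3:** Let $N$ be a connected analytic manifold with a complete metric, and give $M=N\times\mathbb R$ the product metric. The translation $\tau(x,t)=(x,t+10)$ is a Schottky system with one generator, with $D^-=\{t\leq-5\}$ and $D^+=\{t\geq5\}$. The function $\rho=|t|$ is a height function. By Theorem 4.2, if $e$ is the analytic endpoint of a slow isotopy, then $e\tau$ is conjugate to $\tau$ in $G^\omega(M)$.

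**Example 4.4:** Let $\mathbb H$ be the upper half-plane with the hyperbolic metric. It is analytically diffeomorphic to $\mathbb R^2$. Put $d=10^5$ and
$$a(z)=d-\frac1z,\qquad t(z)=z+2d,\qquad b_k=t^kat^{-k}\quad(k\geq1).$$
With $c_k^-=2kd$ and $c_k^+=(2k+1)d$, we have
$$b_k^{\pm1}(z)=c_k^\pm-\frac1{z-c_k^\mp}.$$
Hence the $b_k$ form a Schottky system with half-spaces $D_k^\pm=\{z\in\mathbb H\mid|z-c_k^\pm|\leq1\}$.

**Claim 4.5:** The function $\rho(z)=\operatorname{dist}(z,\sqrt{-1})$ is a height function for the system of Example 4.4, and $r_k\to\infty$.

**Proof:** For real $c$, the function $\log|z-c|$ is 1-Lipschitz on $\mathbb H$. Therefore, distinct half-spaces are at distance at least $\log(d-1)>10$, which is (H1). For the same reason, the 2-neighbourhood of $D_k^\pm$ is contained in $\{|z-c_k^\pm|\leq e^2\}$.

Put $q(z)=(1+|z|^2)/\operatorname{Im}z$. Then $q=2\cosh\rho$, hence $e^\rho\leq q\leq2e^\rho$. Let $z$ be as in (H2), and write $c=c_k^\mp$, $u=|z-c|$ and $w=b_k^{\pm1}z$. We have
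$$u\geq d/2,\qquad c\geq2d,\qquad|w|\geq c/2,\qquad\operatorname{Im}w=u^{-2}\operatorname{Im}z,$$
and $1+|z|^2\leq5\max(u,c)^2$. It follows that
$$\frac{q(w)}{q(z)}\geq\frac{u^2c^2}{20\max(u,c)^2}=\frac{\min(u,c)^2}{20}\geq\frac{d^2}{80}.$$
Thus $\rho(w)-\rho(z)\geq\log(d^2/160)>3$, which is (H2). Finally, $q\geq(2kd-1)^2$ on $D_k^\pm$, so $r_k\to\infty$. ∎

## 5. Countable groups of analytic diffeomorphisms

In this section, $N$ is a connected analytic manifold with a complete metric, and $M=N\times\mathbb H\cong N\times\mathbb R^2$ has the product metric. The maps $a,t,b_k$ act on the second factor and belong to $G^\omega(M)$. The pullbacks of the half-spaces and of $\rho$ give a Schottky system with a height function on $M$.

### 5.1 Absorbing the errors

The half-spaces used for the $k$-th error have to be far away, at a distance we do not control. The following lemma shows that this does not affect the length of the words.

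**Lemma 5.1:** For any sequence of integers $1\leq j(1)<j(2)<\dots$ there exists $g\in G^\omega(\mathbb H)$ such that $gb_kg^{-1}=b_{j(k)}$ for all $k$.

**Proof:** Choose an increasing smooth diffeomorphism $\sigma$ of $\mathbb R$ such that
$$\sigma(x)=x+2d\,(j(k)-k)\quad\text{on }[c_k^--2,\ c_k^++2]$$
for each $k$. Let $\Phi$ be the diffeomorphism of $\mathbb H$ which acts by $\sigma$ on the real part and preserves the imaginary part.

The systems $(b_k)$ and $(b_{j(k)})$ are complete, by Claim 4.5 and Theorem 4.2. The maps $\Phi^{-1}b_{j(k)}\Phi$ therefore form a complete system with half-spaces $D_k^\pm$, and they coincide with $b_k$ near $W_k^-$. By Lemma 3.2, the families $(b_k)$ and $(b_{j(k)})$ are conjugate by an orientation-preserving smooth diffeomorphism of $\mathbb H$. Such a diffeomorphism is isotopic to the identity, and Proposition 3.3 applies. ∎

**Proposition 5.2:** Let $e_1,e_2,\dots\in G^\omega(M)$ be the endpoints of isotopies which are slow at infinity. Then there exist $g,h\in G^\omega(M)$ such that
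$$e_k=hb_kh^{-1}\cdot gb_k^{-1}g^{-1}\quad\text{for all }k.$$
In particular, $e_k$ is a word of length at most $4k+6$ in $a,t,g,h$.

**Proof:** Suppose that the $k$-th isotopy is slow outside a compact set $C_k$. Since $r_j\to\infty$, there is a strictly increasing sequence $j(k)$ such that $C_k\subset\{\rho<r_{j(k)}-5\}$. Apply Theorem 4.2 to the subsystem $(b_{j(k)})$. We obtain $h'\in G^\omega(M)$ such that
$$e_kb_{j(k)}=h'b_{j(k)}(h')^{-1}\quad\text{for all }k.$$
Take $g$ from Lemma 5.1, acting on the second factor, and put $h=h'g$. The bound on the length holds because $b_k$ has length $2k+1$ in $a$ and $t$. ∎

### 5.2 From smooth generators to analytic generators

The next theorem makes no assumption on the topology of $N$.

**Theorem 5.3:** Let $M=N\times\mathbb R^2$ and $f_1,f_2,\dots\in G^\omega(M)$. Suppose that there are $m$ elements of $G^\infty(M)$ in which $f_k$ is a word of length at most $\ell_k$. Then there are $m+4$ elements of $G^\omega(M)$ in which $f_k$ is a word of length at most $\ell_k+4k+6$.

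**Proof:** Write $f_k=w_k(S)$, with $S\in G^\infty(M)^m$. Proposition 2.5 gives $S'\in G^\omega(M)^m$ such that $w_k(S')=e_kf_k$, where $e_k$ is the endpoint of an isotopy which is slow at infinity. Since $f_k$ and $w_k(S')$ are analytic, so is $e_k$. Now $f_k=e_k^{-1}w_k(S')$, and Proposition 5.2 finishes the proof. ∎

The smooth generators are provided by the following results of Le Roux and Mann.

**Theorem 5.4:** ([LM, Theorem 1.2 and Section 4])

**(i)** For any sequence $f_k\in G^\infty(\mathbb R^n)$ there are 17 elements of $G^\infty(\mathbb R^n)$ in which each $f_k$ is a word of length at most $50k+24$.

**(ii)** For any connected manifold $M$ of finite type, $G^\infty(M)$ has the Schreier property. ∎

**Theorem 5.5:**

**(i)** Let $n\geq2$. For any sequence $f_k\in G^\omega(\mathbb R^n)$ there are 21 elements of $G^\omega(\mathbb R^n)$ in which each $f_k$ is a word of length at most $54k+30$.

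**(ii)** If $N$ is of finite type, then $G^\omega(N\times\mathbb R^2)$ has the Schreier property.

**Proof:** Combine Theorem 5.3 and Theorem 5.4, taking $N=\mathbb R^{n-2}$ for (i). ∎

Adding a reflection to the generators, we see that the group of all analytic diffeomorphisms of $\mathbb R^n$, $n\geq2$, is strongly distorted as well. The consequences below are standard for such groups (see [Be], [CF], [LM]).

**Corollary 5.6:** Let $G=G^\omega(\mathbb R^n)$, $n\geq2$.

**(i)** Every action of $G$ by isometries on a metric space has bounded orbits.

**(ii)** $G$ is not the union of a strictly increasing sequence of subgroups.

**(iii)** For any $f\in G$ and any sequence of integers $m_k$, there is a finite subset of $G$ in which $f$ is a word, and each $f^{m_k}$ is a word of length at most $54k+30$.

**Proof:** (i) If the orbit of $x$ is unbounded, choose $f_k$ with $\operatorname{dist}(x,f_kx)>k^2$. By Theorem 5.5 and the triangle inequality, this distance grows at most linearly in $k$, a contradiction.

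(ii) Let $G_1\subsetneq G_2\subsetneq\dots$ have union $G$, and choose $f_k\notin G_k$. The 21 elements given by Theorem 5.5 lie in a single $G_j$. Then $f_j\in G_j$, a contradiction.

(iii) Apply Theorem 5.5 to $f_k=f^{m_k}$, and add $f$ to the generators. ∎

## 6. Normal subgroups

In this section, $N$ is a connected analytic manifold of finite type, $M=N\times\mathbb R$, and $n=\dim M$.

### 6.1 Products of smooth conjugates

This subsection concerns only smooth diffeomorphisms. It uses the standard fragmentation and displacement arguments (compare [BIP], [McD], [Sch]).

For a manifold $U$, let $G_c(U)$ be the group of endpoints of compactly supported isotopies. By the fragmentation lemma ([Ba]), it is generated by the subgroups $G_c(B)$, where $B\subset U$ runs through the **open balls**, that is, the open subsets diffeomorphic to a Euclidean space. We write $[x,y]=xyx^{-1}y^{-1}$.

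**Definition 6.1:** A diffeomorphism of $M$ is called **scattered** if it has the form $\prod_ju_j$, where $u_j\in G_c(B_j)$ and the $B_j$ form a locally finite family of disjoint open balls.

**Theorem 6.2:** Let $Q$ be a connected manifold of finite type. Then every element of $G_c(Q\times\mathbb R)$ is a product of two commutators in this group.

**Proof:** The manifold $Q\times\mathbb R$ is portable in the sense of Burago, Ivanov and Polterovich, and this is [BIP, Theorem 1.18]. ∎

**Lemma 6.3:** Suppose that $f(U)\cap U=\emptyset$ and that $x,y$ are supported in $U$. Then $[x,y]$ is a product of four conjugates of $f^{\pm1}$ by elements of $\langle x,y\rangle$.

**Proof:** The map $fx^{-1}f^{-1}$ is supported in $f(U)$, so it commutes with $x$ and $y$. Hence
$$[x,y]=[[x,f],y]=(xfx^{-1})\,f^{-1}\,(yfy^{-1})\,(yxf^{-1}x^{-1}y^{-1}).\qquad∎$$

**Lemma 6.4:** There is a number $m$ such that every element of $G^\infty(M)$ is a product of at most $m$ scattered diffeomorphisms.

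**Proof. Step 1:** Let $U=Q\times\mathbb R$, with $Q$ connected and of finite type. There is a compact set $K=Q_0\times[-1,1]$ such that any compact subset of $U$ can be moved into $K$ by an element of $G_c(U)$. Choose $\theta\in G_c(U)$ with $\theta(K)\cap K=\emptyset$. Then any compact subset of $U$ is displaced from itself by a conjugate of $\theta$.

By Theorem 6.2 and Lemma 6.3, each element of $G_c(U)$ is a product of eight conjugates of $\theta^{\pm1}$. Apply the fragmentation lemma to $\theta$. We obtain a number $m(U)$ such that each element of $G_c(U)$ is a product of $m(U)$ factors, each belonging to $G_c(B)$ for some open ball $B\subset U$.

**Step 2:** The manifold $M$ is non-compact and of finite type. Hence there is a smooth proper function $r:M\to[-1,\infty)$ which identifies $\{r\geq0\}$ with $V\times[0,\infty)$ for a closed manifold $V$, and such that $\{r<c\}$ is diffeomorphic to $M$ for all $c>0$.

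Let $u_s$ be an isotopy of $M$. Choose $c_1<c_2<\dots$ tending to infinity so fast that the compact sets
$$T_j=\bigcup_su_s(\{|r-c_j|\leq1\})$$
lie in disjoint shells $A_j=\{\alpha_j<r<\beta_j\}$, with $0<\alpha_j\to\infty$. Multiply the velocity of $u_s$ by $\sum_j\chi_j$, where $\chi_j$ is compactly supported in $A_j$ and equal to 1 near $T_j$. The resulting isotopy $v_s$ coincides with $u_s$ on each set $\{|r-c_j|\leq1\}$. Therefore, the isotopy $v_s^{-1}u_s$ is stationary near all the hypersurfaces $\{r=c_j\}$.

It follows that each of $v_1$ and $v_1^{-1}u_1$ is a product of elements of the groups $G_c(U_j)$, for a locally finite family of disjoint open sets $U_j$. Each $U_j$ is diffeomorphic to $M$ or to a component of $V\times\mathbb R$. There are finitely many such diffeomorphism types, so Step 1 applies to all the $U_j$ with the same number of factors. Collecting, for each $\nu$, the $\nu$-th factors from all the $U_j$, we obtain a bounded number of scattered diffeomorphisms. ∎

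**Proposition 6.5:** Suppose that the fixed set of $f\in G^\infty(M)$ has empty interior. Then every element of $G^\infty(M)$ is a product of at most $8m$ conjugates of $f^{\pm1}$ in $G^\infty(M)$.

**Proof:** By Lemma 6.4, it suffices to write a scattered diffeomorphism $u=\prod u_j$, $u_j\in G_c(B_j)$, as a product of eight conjugates.

Choose points $p_j\in B_j$ inductively, so that $f(p_j)\neq p_j$ and $p_j\neq f^{\pm1}(p_i)$ for $i<j$. The set $Z=\{p_j\}$ is closed and disjoint from $f(Z)$. Hence $Z$ has an open neighbourhood $U$ with $f(U)\cap U=\emptyset$.

By Theorem 6.2, $u_j$ is a product of two commutators in $G_c(B_j)$. After a conjugation in $G_c(B_j)$, all four entries of these commutators are supported in $B_j\cap U$. Taking the product over $j$, we find that $u$ is conjugate in $G^\infty(M)$ to a product of two commutators of elements of $G^\infty(M)$ supported in $U$. It remains to apply Lemma 6.3. ∎

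### 6.2 Products of analytic conjugates

**Theorem 6.6:** Let $f\in G^\omega(M)$, $f\neq\mathrm{Id}$. Then every $u\in G^\omega(M)$ is a product of at most $24m$ conjugates of $f^{\pm1}$ in $G^\omega(M)$.

**Proof. Step 1:** Give $M$ the metric of Example 4.3. Since $f$ is analytic and $M$ is connected, the fixed set of $f$ has empty interior. By Proposition 6.5, $u=w(g)$ for a smooth tuple $g$ and a word
$$w(x)=\prod_i x_if^{\pm1}x_i^{-1}$$
with at most $8m$ factors. This word has analytic coefficients. Proposition 2.5 gives an analytic tuple $g'$ with $w(g')=eu$, where $e$ is the endpoint of a slow isotopy. The map $e$ is analytic, and $eu$ is a product of at most $8m$ conjugates of $f^{\pm1}$ in $G^\omega(M)$.

**Step 2:** Apply Step 1 to the translation $u=\tau$. By Example 4.3, $e\tau$ is conjugate to $\tau$ in $G^\omega(M)$. Therefore, $\tau$ itself is a product of at most $8m$ conjugates of $f^{\pm1}$ in $G^\omega(M)$.

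**Step 3:** For an arbitrary $u$, take $e$ from Step 1. By Example 4.3, $e=h\tau h^{-1}\tau^{-1}$ with $h\in G^\omega(M)$. By Step 2, $e$ is a product of at most $16m$ conjugates of $f^{\pm1}$. Hence $u=e^{-1}(eu)$ is a product of at most $24m$ such conjugates. ∎

**Corollary 6.7:** Every element of $G^\omega(M)$ is a product of at most $24m$ time-one maps of complete analytic vector fields.

**Proof:** Apply Theorem 6.6 to $f=\tau$. ∎
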